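\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\title{Circle bundles over large surfaces need many tetrahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the smallest triangulation of $\Sigma_g\times S^1$, where $\Sigma_g$ is the closed orientable surface of genus $g\ge 2$, has exactly $12g-6$ tetrahedra.

More generally, an orientable circle bundle over a closed surface $F$ with $\chi(F)\le -2$ needs at least $6-6\chi(F)$ tetrahedra. This many suffice when the Euler number $e$ satisfies $|e|\le 1-\chi(F)$. The proof orders the vertices of a large cover at random and counts the edges that cannot be recovered by closing triangles.

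For these manifolds, this establishes a formula conjectured by Martelli and Petronio in 2004.
\end{abstract}

\section{Introduction}

A closed surface $F$ with $\chi(F)\le 0$ can be cut into $2-2\chi(F)$ triangles, and a triangular prism can be cut into three tetrahedra. Hence $F\times S^1$ has a triangulation with $6-6\chi(F)$ tetrahedra. In this paper we prove that, when $\chi(F)\le -2$, no orientable circle bundle over $F$ has a smaller one. Here a \emph{triangulation} is a finite set of tetrahedra whose faces are glued in pairs; it need not be a simplicial complex. The \emph{complexity} $c(M)$ of a closed $3$-manifold $M$ is the least number of tetrahedra in a triangulation of $M$.

The construction looks efficient, but a competing triangulation has no reason to respect the fibres. The usual geometric obstruction is also missing, since a circle bundle has zero simplicial volume.

Martelli and Petronio~\cite{MP} gave explicit upper bounds on the complexity of Seifert manifolds and conjectured that they are all sharp. For the product, their bound and the best earlier lower bound known to us, which follows from a theorem of Nakamura~\cite{Nak}, read
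\[
4g-2\le c(\Sigma_g\times S^1)\le 12g-6 .
\]
We close this gap and show that
\[
c(\Sigma_g\times S^1)=12g-6\qquad\text{for all } g\ge 2 .
\]
As far as we know, this is the first family of closed $3$-manifolds with unbounded first Betti number whose complexity is known exactly.

\subsection{Topological and probabilistic context}

The statement belongs to $3$-manifold topology, while the method comes from the enumeration of graphs. We describe the two in turn.

\subsubsection{Lower bounds on complexity}

The theory of complexity was developed by Matveev~\cite{Mat}. A single triangulation gives an upper bound, but lower bounds are hard to obtain. Matveev and Pervova~\cite{MatPer} proved a general one in terms of homology, which gives $c(\Sigma_g\times S^1)\ge 2g$. Jaco, Rubinstein and Tillmann~\cite{JRT} determined the complexity of an infinite family of lens spaces. Their approach led to bounds in terms of the $\Z/2$-Thurston norm~\cite{JRST,Nak}, and to further infinite families of small Heegaard genus. Lens spaces remain a subject of current work~\cite{HS}. Lackenby and Purcell~\cite{LP} estimated the complexity of fibred hyperbolic manifolds up to factors depending on the fibre.

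More is known when there is boundary. Frigerio, Martelli and Petronio~\cite{FMP} found the complexity of many hyperbolic manifolds with geodesic boundary. The product $\Sigma_g\times[0,1]$ needs exactly $10g-4$ tetrahedra~\cite{BFP,JJST}. The arguments for it start from the triangles in the boundary, which a closed manifold does not have.

\subsubsection{Random orderings}

To count regular graphs with many triangles, van der Hoorn, Lippner and Mossel~\cite{HLM} relabel the vertices at random and reveal the edges in the resulting order. An edge that closes a triangle carries little information. The expected number of the remaining edges is a sum of local terms, which they bound.

We run the same experiment with a different notion of information. An edge that closes a triangle is not needed to generate the fundamental group. So the edges that are needed must be numerous when the first Betti number is large, and a local upper bound on their number becomes a lower bound on the size of the triangulation.

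For simplicial complexes, averages of this kind are the $\mu$-numbers of Bagchi and Datta~\cite{BD}. Murai and Novik~\cite{MN} used them to bound the number of generators of the fundamental group. The invariant $\sigma$ below is, up to normalization, the separation index of~\cite{BDSS}. Our use of it on finite covers is close to Gaboriau's theory of cost~\cite{Gab}.

The results for simplicial complexes do not apply here. In covers pulled back from the base, a triangulation of a circle bundle may keep its loops and parallel edges. Covers that unwrap the fibre increase the number of tetrahedra without increasing the Betti number. Most of our work goes into showing that loops and parallel edges pay for the damage they do.

\subsection{Results}

All $3$-manifolds below are closed, connected and orientable. The base surface of a circle bundle need not be orientable.

\subsubsection{Complexity of circle bundles}

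\begin{theorem}\label{thm:main}
Let $M$ be a circle bundle with Euler number $e$ over a closed surface $F$ with $\chi(F)\le -2$. Then
\[
c(M)\ge 6-6\chi(F),
\]
and equality holds if $|e|\le 1-\chi(F)$.
\end{theorem}

Over $\Sigma_g$, the range $|e|\le 2g-1$ contains the product, the unit tangent bundle, and all flat bundles. The upper bound is due to Martelli and Petronio; the lower bound is new. Their conjectured value is $6-6\chi(F)+\max\{0,|e|-1+\chi(F)\}$. We do not determine the complexity when the last term is positive.

\subsubsection{Complexity of Seifert manifolds}

Passing to a cover gives a bound in the presence of exceptional fibres.

\begin{theorem}\label{thm:seifert}
If $M$ is a Seifert manifold whose base orbifold $\mathcal O$ has $\chi(\mathcal O)<0$, then $c(M)>6|\chi(\mathcal O)|$.
\end{theorem}

By Theorem~\ref{thm:main}, the constant $6$ cannot be increased. The exact formula of~\cite{MP} for manifolds with exceptional fibres is not proved here.

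\section{Proofs}

\subsection{The number of tetrahedra in a circle bundle}

Put $\beta=-\chi(F)\ge 2$. We prove matching upper and lower bounds. The construction for the upper bound is known (compare \cite{MP,Mnev}), and we include it for completeness.

\begin{proof}[Proof of Theorem~\ref{thm:main} (Upper bound)]
Triangulate $F$ with one vertex and $2+2\beta$ triangles. Over each triangle $\Delta$ take the solid torus $\Delta\times\R/\Z$. Start with a horizontal section and raise its three corners by $1$, one after another. Each step sweeps out a tetrahedron, and the three tetrahedra fill the solid torus.

The annulus over a side of $\Delta$ is cut into two triangles by two edges whose slopes differ by $1$. Any two such annuli can be identified by a fibre-preserving simplicial map, in either direction on the fibre. So the solid tori can be glued into an orientable circle bundle over $F$ with $6+6\beta$ tetrahedra.

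Give each annulus the foliation by lines whose slope is the mean of its two slopes. The gluings preserve these foliations, so they define a connection over the $1$-skeleton of $F$. The three mean slopes around $\Delta$ add up to $\frac12$ or $-\frac12$, according to the cyclic order in which the corners were raised. The Euler number is the sum of these $2+2\beta$ terms. Their signs can be chosen freely, so every integer $e$ with $|e|\le 1+\beta$ occurs.
\end{proof}

For the lower bound we need some standard facts. A \emph{spine} of $M$ is a subpolyhedron whose complement is an open ball. It is \emph{almost simple} if the link of each of its points embeds in the complete graph $K_4$. A point whose link is all of $K_4$ is a \emph{true vertex}. The following hold whenever $M$ is irreducible and $\pi_1(M)$ is infinite~\cite[Sections 2.2 and 4.2]{Mat}.
\begin{itemize}
\item[(M1)] Every almost simple spine of $M$ has at least $c(M)$ true vertices.
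\item[(M2)] Some triangulation of $M$ with $c(M)$ tetrahedra has a single vertex.
\item[(M3)] In such a triangulation, no edge of degree $q\le 3$ lies in $q$ distinct tetrahedra.
\end{itemize}

Let $G=\pi_1(F)$. This group is torsion-free, residually finite and left-orderable (see~\cite{BRW} for the last property). The projection $\pi_1(M)\to G$ is onto and has kernel $\Z$. Fix normal subgroups $G_1\supset G_2\supset\cdots$ of finite index in $G$ with trivial intersection.

In a one-vertex triangulation of $M$ every edge is a loop. We call an edge \emph{null} if its image in $G$ is trivial. Among the one-vertex triangulations with $n=c(M)$ tetrahedra, let $T$ be one with the fewest null edges. Since $\chi(M)=0$, it has $n+1$ edges.

The link $L$ of the vertex of $T$ is a triangulated sphere. Its vertices are the
\[
m=2n+2
\]
ends of edges, which we call \emph{half-edges}. Its edges are the corners of the faces of $T$. We write $\bar h$ for the other end of the edge with end $h$. The \emph{label} $\lambda(h)\in G$ is the image of that edge, traversed from $h$ to $\bar h$. Thus $\lambda(\bar h)=\lambda(h)^{-1}$. A half-edge is null if its label is $1$. As $G$ is torsion-free, $\lambda(\bar h)\ne\lambda(h)$ when $h$ is not null.

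\begin{definition}
Let $S\subset G\setminus\{1\}$ be the set of labels of non-null half-edges. Let $\Lambda$ be the simple graph on $S$ in which two distinct labels are adjacent if they are carried by adjacent vertices of $L$.
\end{definition}

\begin{definition}
Let $H$ be a finite graph. Arrange its vertices and one extra point $*$ in a uniformly random order. Then $\sigma(H)$ is the expected number of components of the subgraph induced by the vertices that precede $*$.
\end{definition}

The theorem comes from comparing two estimates for $\sigma(\Lambda)$. The first is global and uses a random ordering.

\begin{lemma}\label{lem:random}
$\sigma(\Lambda)>1+\beta$.
\end{lemma}

The second is local, and is proved in Section~\ref{sec:link}.

\begin{lemma}\label{lem:link}
If $T$ has a null edge, then $12\,\sigma(\Lambda)\le m$. Otherwise $12\,\sigma(\Lambda)\le m+6$.
\end{lemma}

To recover the loss in the second case we use one more lemma. Let $M_i\to M$ be the cover corresponding to the preimage of $G_i$.

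\begin{lemma}\label{lem:contract}
If $T$ has no null edge, then
\[
\limsup_{i\to\infty}\frac{c(M_i)}{[G:G_i]}\le \frac{n^2(n-1)(n-2)}{(n+1)^3}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} (Lower bound)]
If $T$ has a null edge, then Lemmas~\ref{lem:random} and~\ref{lem:link} give $12+12\beta<2n+2$. So $n\ge 6\beta+6$, as required. If it has none, they give $12+12\beta<2n+8$. In either case
\begin{equation}\label{eq:weak}
c(M)\ge 6\beta+3 .
\end{equation}

Suppose now that $T$ has no null edge. The manifold $M_i$ is a circle bundle over a surface of Euler characteristic $-\beta[G:G_i]$, so \eqref{eq:weak} applies to it as well. With Lemma~\ref{lem:contract} this gives
\[
6\beta\le\frac{n^2(n-1)(n-2)}{(n+1)^3}= n-5-\frac{n^3-14n^2-14n-5}{(n+1)^3}.
\]
By \eqref{eq:weak} we have $n\ge 15$, and then the last numerator is positive. Hence $n>6\beta+5$.
\end{proof}

We now prove the two lemmas that involve covers.

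\begin{proof}[Proof of Lemma~\ref{lem:random}]
The set $S$ is symmetric and generates $G$. Let $Z$ be the $2$-complex obtained from the simple Cayley graph of $(G,S)$ by filling the triangle $\{x,xa,xb\}$ for every $x\in G$ and every edge $ab$ of $\Lambda$. All three corners of a face of $T$ appear in $L$, so the link of every vertex of $Z$ is $\Lambda$.

There is a finite set $A\subset G$ whose induced subcomplex $Z[A]$ has nonzero first homology. To see this, map $Z$ equivariantly to the hyperbolic plane; the images of the cells have bounded diameter. Approximate a large circle about a point $o$ by a closed edge path, and let $A$ be the vertex set of this path. The image of $Z[A]$ misses $o$, and the path winds around $o$.

Let $Z_i=G_i\backslash Z$, a complex with $d=[G:G_i]$ vertices. We take $i$ so large that $Z_i$ agrees with $Z$ on balls of a fixed large radius. Reading labels along loops gives a surjection $\pi_1(Z_i)\to G_i$.

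Order the vertices of $Z_i$ uniformly at random. The \emph{lower link} of a vertex $x$ is the subgraph of its link induced by the neighbours that precede $x$. For each $x$ and each component of its lower link, select one edge from $x$ to that component. Let $Y$ be the spanning subgraph formed by the selected edges. Its expected number of edges is $d\,\sigma(\Lambda)$.

Every edge of $Z_i$ is homotopic, relative to its ends, to a path in $Y$. Indeed, if $y$ and $y'$ are adjacent in the lower link of $x$, then the edge $xy'$ is homotopic to $xy$ followed by $yy'$. The last edge joins two vertices that precede $x$, so the assertion follows by induction along the order. Thus $Y$ is connected and $\pi_1(Y)$ surjects onto $G_i$.

Choose at least $d/|A|^2$ pairwise disjoint translates of $A$ in $Z_i$. Call a translate \emph{early} if all its vertices precede all its outside neighbours. This has a positive probability that does not depend on $i$. For an early translate, the induction above takes place inside the copy of $Z[A]$. So $Y$ contains a cycle in that copy. The cycle lifts to $Z$, and therefore maps to the identity of $G_i$.

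These cycles are disjoint, so they are independent in the kernel of the surjection $H_1(Y;\Q)\to H_1(G_i;\Q)$. Since $b_1(G_i)\ge 1+d\beta$, we obtain
\[
|E(Y)|=d-1+b_1(Y)\ge d(1+\beta)+\#\{\text{early translates}\}.
\]
The last term has positive expectation. Taking expectations and dividing by $d$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
Fix a left order on $G$, and direct each edge of $T$ so that its label is positive. Lift $T$ to a triangulation $T_i$ of $M_i$. It has $d=[G:G_i]$ vertices and $dn$ tetrahedra, and $n+1$ edges leave each vertex. For large $i$ every tetrahedron has four distinct vertices. Its edges order them linearly, so their out-degrees within the tetrahedron are $3,2,1,0$.

Let each vertex independently choose a uniformly random outgoing edge. A given tetrahedron contains no chosen edge with probability
\[
\theta=\frac{n(n-1)(n-2)}{(n+1)^3}.
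\]
Fix an outcome with at most $\theta dn$ such tetrahedra.

The cycles formed by chosen edges are directed and pairwise disjoint. Each spells a positive, hence nontrivial, element of $G_i$. Their minimum length therefore tends to infinity with $i$, and there are $o(d)$ of them. Discard one edge from each cycle and extend the remaining forest to a spanning tree. An edge lies in at most $6n$ tetrahedra, so at most $\theta dn+o(d)$ tetrahedra contain no edge of this tree.

The complement of the dual $2$-skeleton of $T_i$ consists of $d$ open balls. Deleting the open $2$-cells dual to the tree edges merges them into one. The result is an almost simple spine of $M_i$, whose true vertices correspond to the tetrahedra containing no tree edge. Now apply (M1).
\end{proof}

\subsection{The link of a minimal triangulation}\label{sec:link}

It remains to prove Lemma~\ref{lem:link}. Suppose the labels are listed in some fixed order, and let $k(a)$ be the number of neighbours of $a$ in $\Lambda$ that are listed before it. In the random experiment, the first label $a$ of any component precedes $*$, while its $k(a)$ earlier neighbours follow $*$. For a given $a$ this has probability $1/((k(a)+1)(k(a)+2))$. Hence
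\begin{equation}\label{eq:list}
12\,\sigma(\Lambda)\le\sum_{a\in S}\frac{12}{(k(a)+1)(k(a)+2)} .
\end{equation}
We call the summand the \emph{price} of $a$. It is $6$ if $k(a)=0$, it is $2$ if $k(a)=1$, and it is at most $1$ if $k(a)\ge2$. Our aim is a list in which each half-edge pays for one unit of price.

We first collect three facts about $L$ and $\Lambda$. The first is an instance of Matveev's disc replacement move~\cite{Mat}.

\begin{claim}\label{cl:short}
The graph $L$ has no loops. If two half-edges $h,h'$ are joined by two different edges of $L$, then $h'=\bar h$.
\end{claim}

\begin{proof}
Suppose not. Then $L$ has a cycle of length $j\in\{1,2\}$ whose vertices are ends of distinct edges of $T$. Let $h$ be one of its vertices; then $\bar h$ is not on the cycle.

Let $P$ be the spine dual to $T$, which has $n$ true vertices. The boundary sphere of the ball $M\setminus P$ has the cell structure dual to $L$. Its polygons $h$ and $\bar h$ are the two sides of one $2$-cell $C$ of $P$. Our cycle gives a simple closed curve on this sphere that crosses $j$ edges and runs through $j$ polygons. These polygons lie over distinct $2$-cells, so we may draw the curve so that it projects injectively to $P$. Attach to $P$ a disc that spans the curve inside the ball. This creates $j$ new true vertices and divides the ball in two.

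The curve cuts $C$ into two open discs. On the side $h$ they face different balls, and on the side $\bar h$ they face the same ball. So one of them separates the two balls. Its closure contains the $j$ new true vertices. It also contains an old one, because the curve enters and leaves the polygon $h$ through different sides. Deleting this open disc leaves an almost simple spine with fewer than $n$ true vertices, contrary to (M1).
\end{proof}

\begin{claim}\label{cl:conn}
The graph $\Lambda$ is connected.
\end{claim}

\begin{proof}
Let $K$ be the $2$-complex with one vertex, one edge for each pair $\{a,a^{-1}\}\subset S$, and one triangle for each face of $T$ without null sides. Its fundamental group is obtained from $\pi_1(M)$ by killing the null edges and identifying edges with equal labels. So $\pi_1(K)$ surjects onto $G$ with cyclic kernel. Up to multiple edges, the link of the vertex of $K$ is $\Lambda$.

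Suppose $S$ is the union of two nonempty disjoint sets with no edge of $\Lambda$ between them. Split the vertex of $K$ in two accordingly. If some edge joins the two new vertices, then $\pi_1(K)$ has $\Z$ as a free factor. If none does, then $K$ is a wedge of two subcomplexes, each containing an edge that is nontrivial in $G$. In both cases $\pi_1(K)$ is a nontrivial free product, and it is not $\Z/2*\Z/2$. Such a group has no nontrivial cyclic normal subgroup, so $\pi_1(K)\cong G$. But the group of a closed surface is not a nontrivial free product.
\end{proof}

For a non-null half-edge $h$, let $\nu(h)$ be its number of null neighbours in $L$.

\begin{claim}\label{cl:dual}
A non-null half-edge $h$ has exactly $\nu(\bar h)$ neighbours with label $\lambda(h)$.
\end{claim}

\begin{proof}
A side of a face has a corner at each of its ends. This matches the edges of $L$ at $h$ with those at $\bar h$. The corner at $h$ joins two equal labels exactly when the opposite side of the face is null. This happens exactly when the corner at $\bar h$ leads to a null half-edge. By Claim~\ref{cl:short}, none of these edges of $L$ is a loop or is doubled.
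\end{proof}

Let $m_0$ be the number of null half-edges, and let $w(a)$ be the number of half-edges with label $a$. Then $w(a)=w(a^{-1})$ and $\sum_{a\in S} w(a)=m-m_0$. Call $a\in S$ \emph{special} if some half-edge with label $a$ has a null neighbour, and \emph{ordinary} otherwise.

A special label has at least two half-edges with null neighbours. Indeed, if $\nu(h)\ge1$, then Claim~\ref{cl:dual} gives a neighbour $\bar h'$ of $\bar h$ with the same label, and then gives $\nu(h')\ge 1$.

\begin{definition}
A \emph{block} of $a\in S$ is a component $B$ of the subgraph of $L$ induced by the half-edges with label $a$. A \emph{pocket} of $B$ is a face of the plane graph $B$ that contains a vertex of $L$. The \emph{rim} of a pocket is the set of vertices in it that are adjacent to $B$. We write $|B|$ for the number of vertices of $B$, $p(B)$ for its number of pockets, and $y(B)=\max\{0,p(B)-2\}$.
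\end{definition}

Every rim induces a connected subgraph of $L$. To see this, walk around the boundary of the pocket and list the edges that leave $B$ into it. Two consecutive edges are sides of a common triangle, so their outer ends are equal or adjacent.

\begin{claim}\label{cl:pockets}
We have $p(B)\le 1$ if $|B|\le 2$, and $p(B)\le2$ if $|B|=3$. If $m_0>0$, then $\sum_B y(B)\le m_0-2$.
\end{claim}

\begin{proof}
Blocks are simple graphs by Claim~\ref{cl:short}, which gives the first sentence. Put $x(h)=\max\{0,\nu(h)-2\}$. By Claim~\ref{cl:dual}, a block $B$ has at most $|B|+\frac12\sum_{h\in B}x(\bar h)$ edges. Euler's formula then gives $y(B)\le\frac12\sum_{h\in B}x(\bar h)$.

Suppose that $u\ge1$ non-null half-edges have $\nu\ge3$. With the null half-edges they span a simple bipartite planar graph, which has at most $2(m_0+u)-4$ edges. So $\sum_h x(h)\le 2m_0-4$. This also holds if $u=0$, since $m_0\ge2$.
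\end{proof}

We now list the labels. The first one, the \emph{root}, is chosen to be special if $m_0>0$. After that we repeatedly apply the first of the following rules that is available.
\begin{enumerate}
\item[(R1)] List a label that has at least two listed neighbours in $\Lambda$.
\item[(R2)] List a special label that has a listed neighbour.
\item[(R3)] List any label that has a listed neighbour.
\end{enumerate}
By Claim~\ref{cl:conn}, all labels are eventually listed. Call a half-edge \emph{known} if it is null or its label is already listed.

\begin{claim}\label{cl:rim}
Let $B$ be a block of a listed label $a$. If the rim of a pocket of $B$ contains both known and unknown half-edges, then (R1) or (R2) is available.
\end{claim}

\begin{proof}
The rim is connected, so it contains an unknown half-edge $h$ adjacent to a known half-edge $h'$. The label $\lambda(h)$ is adjacent to $a$ in $\Lambda$. If $h'$ is null, then $\lambda(h)$ is special. Otherwise $\lambda(h')$ is a second listed neighbour of $\lambda(h)$. It differs from $a$ because $h'$ is adjacent to $B$ without belonging to it.
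\end{proof}

When a label $b$ is listed by (R3), choose a half-edge with label $b$ that is adjacent to a block of a listed label. \emph{Charge} the step to the pocket of that block which contains this half-edge. By Claim~\ref{cl:rim}, the rim of a pocket has no known vertex at the moment when it is charged. In particular, no pocket is charged twice.

Let $f(a)$ be the number of charged pockets of blocks of $a$. Define the \emph{load} of $a$ by
\[
\ell(a)=\begin{cases}1+f(a)& \text{if $a$ is ordinary,}\\ 2+f(a)&\text{if $a$ is special.}\end{cases}
\]
Apart from the root, a special label has price at most $2$. An ordinary label has price at most $1$ unless it is listed by (R3), in which case its price is $2$ and it causes one charge. So \eqref{eq:list} gives
\begin{equation}\label{eq:load}
12\,\sigma(\Lambda)\le 4+\sum_{a\in S}\ell(a)\quad\text{if } m_0>0,\qquad
12\,\sigma(\Lambda)\le 5+\sum_{a\in S}\ell(a)\quad\text{if } m_0=0 .
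\end{equation}

Write $y(a)$ for the sum of $y(B)$ over the blocks of $a$.

\begin{claim}\label{cl:load}
Unless $a$ is an ordinary root, $\ell(a)\le w(a)+y(a)$. The inequality is strict if $a$ has a block with at least four vertices, or if at least four half-edges with label $a$ have null neighbours.
\end{claim}

\begin{proof}
By Claim~\ref{cl:pockets}, every block satisfies $p(B)\le |B|+y(B)$, with strict inequality if $|B|\ge4$.

Let $a$ be ordinary. It has a neighbour in $\Lambda$ that was listed before it. A half-edge with that label lies in the rim of a pocket of some block of $a$, and this pocket is never charged. So $\ell(a)\le\sum_B p(B)$, where $B$ runs over the blocks of $a$, and the claim follows.

Let $a$ be special. Consider those of its blocks that have a null neighbour, and let $W\ge2$ be their total number of vertices. Each has a pocket that is never charged. So such a block receives no charge if $|B|\le2$, and at most $1+y(B)$ charges otherwise. Summing over the remaining blocks $B'$ of $a$ separately, we get
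\[
\ell(a)\le 2+\lfloor W/3\rfloor+\sum_B y(B)+\sum_{B'}p(B').
\]
Finally, $2+\lfloor W/3\rfloor\le W$ for $W\ge2$, with strict inequality for $W\ge4$.
\end{proof}

We finish by distinguishing cases according to the null edges.

\subsubsection{No null edge, or several}

\begin{proof}[Proof of Lemma~\ref{lem:link} (all cases but one)]
Suppose $m_0=0$. By Claim~\ref{cl:dual} every block is a single vertex, so $y$ vanishes. The root $a$ has load at most $1+w(a)$. Then Claim~\ref{cl:load} and \eqref{eq:load} give $12\,\sigma(\Lambda)\le m+6$.

Suppose $m_0>0$ and some label $a$ has a block with at least four vertices. By Claim~\ref{cl:dual}, at least four half-edges with label $a^{-1}$ have null neighbours. So Claim~\ref{cl:load} is strict for both $a$ and $a^{-1}$, which are distinct. With Claim~\ref{cl:pockets} we get
\[
12\,\sigma(\Lambda)\le 4+(m-m_0)+(m_0-2)-2=m .
\]

Suppose $m_0\ge4$ and every block has at most three vertices. Then $y$ vanishes, and $12\,\sigma(\Lambda)\le 4+m-m_0\le m$.
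\end{proof}

\subsubsection{One null edge}

In the remaining case there is exactly one null edge $z$, with ends $z^+$ and $z^-$, and every block has at most three vertices. The triangulations built from prisms are of this kind. For them $z$ is a fibre and $\Lambda$ is a cycle of length $n$.

\begin{claim}\label{cl:tree}
Every block is a tree, and $z^+$ is not adjacent to $z^-$.
\end{claim}

\begin{proof}
Suppose a block is a triangle $h_1h_2h_3$. By Claim~\ref{cl:dual}, each $\bar h_i$ is adjacent to both $z^+$ and $z^-$. The sides of the triangle are corners of three faces of $T$, each having $z$ as its opposite side. The two of these faces that meet at $\bar h_i$ use different ends of $z$ there. So the three faces form a disc, centred at the vertex of $T$, whose boundary runs three times around $z$ in the same direction.

The three faces meet $L$ in the triangle and in a connected graph on $z^\pm,\bar h_1,\bar h_2,\bar h_3$, which is disjoint from the triangle. Replace the central part of the disc by the disc that the triangle bounds in $L$ on the side away from this graph. We obtain an embedded complex in $M$ consisting of a circle and a disc attached to it with degree $3$.

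Let $N$ be a regular neighbourhood of this complex. Its boundary is connected because $H_2(N;\Z/2)=0$, and $\chi(\partial N)=2\chi(N)=2$. So $\partial N$ is a sphere, and $\pi_1(N)=\Z/3$ is a free factor of $\pi_1(M)$. This is impossible, as $\pi_1(M)$ is torsion-free. Hence all blocks are trees.

An edge $z^+z^-$ of $L$ would be a corner of a face with three null sides. Since $T$ is connected and has non-null edges, some tetrahedron would then have such a face and also a non-null edge. At its vertex opposite that face we would find three mutually adjacent half-edges with the same nontrivial label. We have just excluded this.
\end{proof}

\begin{claim}\label{cl:noR3}
Suppose that some special label is listed and some label is unlisted. Then (R1) or (R2) is available.
\end{claim}

\begin{proof}
The graph $L-\{z^+,z^-\}$ is connected, because a path through $z^\pm$ can be rerouted along the neighbours of $z^\pm$. In the subgraph induced by the known non-null half-edges, take a component $U$ that has a null neighbour. Some block $B\subset U$ is adjacent to an unknown half-edge. Either $B=U$, or $B$ is adjacent to another block in $U$. In both cases $B$ also has a known neighbour outside itself. As $B$ is a tree, it has only one pocket, and Claim~\ref{cl:rim} applies.
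\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:link} (the remaining case)]
By Claim~\ref{cl:noR3}, rule (R3) is never used. So ordinary labels have load $1$ and special labels have load $2$. If $w(a)\ge3$ for some $a$, then $\ell\le w-1$ at both $a$ and $a^{-1}$, and \eqref{eq:load} gives $12\,\sigma(\Lambda)\le 4+(m-2)-2=m$.

Assume therefore that $w(a)\le2$ for all $a$. Then $\nu(h)\le1$ for all non-null $h$, by Claim~\ref{cl:dual}. A face containing $z$ has one corner at $z^+$ and one at $z^-$, and these lead to half-edges with equal labels. It follows that every special label has exactly one half-edge adjacent to $z^+$, and that its other half-edge is adjacent to $z^-$. Thus the neighbours of $z^+$, in cyclic order, carry distinct labels $a_1,\dots,a_q$. These are all the special labels, and $q$ is the degree of $z$.

Consecutive $a_j$ are distinct and nontrivial, so each tetrahedron around $z$ has $z$ as only one of its six edges. Hence $z$ lies in $q$ distinct tetrahedra, and $q\ge4$ by (M3). If $q=4$, these tetrahedra form an octahedron with axis $z$. Retriangulate it around one of its other axes. The new edge has label $a_1^{-1}a_3\ne1$. We get a one-vertex triangulation with $n$ tetrahedra and no null edge, contrary to the choice of $T$. So $q\ge5$.

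The special labels form a cycle $C_q$ in $\Lambda$. The number of components of an induced subgraph of $C_q$ is its number of vertices minus its number of edges, plus $1$ if it is the whole cycle. Therefore
\[
\sigma(C_q)=\frac q2-\frac q3+\frac1{q+1}.
\]
Now make a new list, starting with all the special labels. By Claim~\ref{cl:noR3} it can be completed using (R1) alone. Let $r$ be the number of ordinary labels. In the random experiment, a component either contains a component of the corresponding subgraph of $C_q$, or its first label is ordinary. Arguing as for \eqref{eq:list}, we obtain
\[
12\,\sigma(\Lambda)\le 12\,\sigma(C_q)+r=2q+\frac{12}{q+1}+r\le 2q+2+r\le m .
\]
This completes the proof of Lemma~\ref{lem:link}, and with it that of Theorem~\ref{thm:main}.
\end{proof}

\subsection{Seifert manifolds}

Exceptional fibres can be removed by a cover that does not unwrap the regular fibre.

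\begin{proof}[Proof of Theorem~\ref{thm:seifert}]
The orbifold $\mathcal O$ is hyperbolic, so it has a finite cover, of some degree $d$, by an orientable surface $F$. Here $\chi(F)=d\chi(\mathcal O)\le-2$. The preimage of $\pi_1(F)$ in $\pi_1(M)$ defines a cover $M'\to M$ of degree $d$, and $M'$ is a circle bundle over $F$. Lifting a minimal triangulation of $M$ and applying Theorem~\ref{thm:main} gives
\[
d\,c(M)\ge c(M')\ge 6d\,|\chi(\mathcal O)|+6 . \qedhere
\]
\end{proof}

\end{document}
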